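\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\smallsetminus}
\newcommand{\hra}{\hookrightarrow}
\DeclareMathOperator{\Dax}{Dax}
\DeclareMathOperator{\dax}{dax}
\DeclareMathOperator{\FQ}{FQ}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\inte}{int}

\title{Light bulb tricks for all surfaces, and duals in the interior}
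\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify up to smooth isotopy the neat embeddings of a compact surface in an oriented 4-manifold, when each component has a dual sphere in the boundary. There is no condition on genus, orientability or fundamental groups. The classifying invariant is the homology class of the double curves of a homotopy, and for a disk it is the Dax invariant. We also answer the question of Kosanovi\'c and Teichner about disks with a dual in the interior: the Dax invariant is not complete in general, but it is complete if the dual is $\pi_1$-negligible. For such duals we classify oriented surfaces of every genus, closed ones included, and show that concordance implies isotopy.
\end{abstract}

\maketitle

\section{Introduction and main results}

A dual sphere is one of the few hypotheses under which algebraic topology decides whether two surfaces in a 4-manifold are smoothly isotopic. This was discovered by Gabai, whose light bulb theorem (LBT) for 2-spheres \cite{G1} was extended to all fundamental groups by Schneiderman and Teichner \cite{ST}. For disks Gabai found a further obstruction, the Dax invariant \cite{G2}, and Kosanovi\'c and Teichner proved that it is the only one when the dual lies in the boundary \cite[Thm.~1.1]{KT}. We extend their theorem from the disk to all surfaces, and we settle the problem they left open about duals in the interior.

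We work in the smooth category. Throughout, $M$ is a compact, connected, oriented 4-manifold with $\pi=\pi_1M$, and $\Sigma$ is a compact surface. A map $\Sigma\to M$ is \emph{neat} if it is transverse to $\partial M$ and the preimage of $\partial M$ is $\partial\Sigma$. Embeddings are parametrized and neat, and homotopies and isotopies are rel.\ boundary. We say that a link $k\colon\partial\Sigma\hra\partial M$ \emph{has duals} if there are disjoint embedded spheres $G_j\subset\partial M$, one for each component $\Sigma_j$ of $\Sigma$, such that $G_j$ meets $k$ transversely in a single point, which lies on $k(\partial\Sigma_j)$.

\begin{theorem}\label{thm:main}
Let $\Sigma$ be a compact surface, not necessarily connected or orientable, and assume that $k\colon\partial\Sigma\hra\partial M$ has duals. Then embeddings $F_0,F_1\colon\Sigma\hra M$ with boundary $k$ are isotopic if and only if they are homotopic and the invariant $\Dax(F_0,F_1)$ of Definition~\ref{def:Dax} is zero.
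\end{theorem}

For $\Sigma=D^2$ our invariant is that of \cite{G2,KT}, and Theorem~\ref{thm:main} is \cite[Thm.~1.1]{KT}, which our proof uses. Theorem~\ref{thm:values} below adds that all values of the invariant occur.

An \emph{interior dual} of a connected surface is an embedded sphere $G\subset\inte M$ with trivial normal bundle that meets the surface transversely in a single point. It is \emph{$\pi_1$-negligible} if $\pi_1(M\sm G)\to\pi$ is an isomorphism. Directly after their Theorem~1.1, Kosanovi\'c and Teichner ask whether it remains true for disks with a common interior dual. The answer is no.

\begin{theorem}\label{thm:interior}
\leavevmode
\begin{enumerate}
\item There is a 4-manifold $M$, with $\pi$ free of rank two, containing infinitely many homotopic disks that have a common interior dual and pairwise vanishing relative Dax invariants, and no two of which are isotopic.
\item In any $M$, homotopic disks with a common $\pi_1$-negligible interior dual are isotopic if and only if their relative Dax invariant vanishes.
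\end{enumerate}
\end{theorem}

Isotopies are allowed to cross the dual in both parts. The closest earlier result is due to Schwartz \cite{S}: for a $\pi_1$-negligible dual and vanishing Freedman--Quinn invariant, one disk is isotopic to the other with self-referential tubes attached. Part (2) is the case of a disk in Theorem~\ref{thm:negligible}, which treats all connected oriented surfaces.

\subsection{The relative Dax invariant for neat surfaces}

Assume that each component of $\Sigma$ has nonempty boundary, and fix a map $f\colon\Sigma\to M$ with boundary $k$. No duals are needed here. Let $\wt\Sigma\to\Sigma$ be the pullback of the universal cover $\wt M\to M$, and put
\[
\wt Q=\{(x,y)\in\wt\Sigma\times\wt\Sigma : y\neq gx\text{ for all }g\in\pi\sm1\},
\qquad Q=\wt Q/(\pi\times\Z/2).
\]
Here $\pi$ acts diagonally and $\Z/2$ exchanges the factors. The diagonal gives a copy $\Delta\subset Q$ of $\Sigma$, and $Q\sm\Delta$ is a covering space of the unordered two-point configuration space of $\Sigma$. The pair $(Q,\Delta)$ depends only on the effect of $f$ on fundamental groups. Homology of subspaces of $Q$ is always taken in the local system $o_x\otimes o_y$, where $o$ is the orientation system of $\Sigma$. For oriented $\Sigma$ this means integer coefficients.

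The double points of a generic immersion homotopic to $f$ are points of $Q$, and they define a class $\mu(f)\in H_0(Q,\Delta)$. During a generic homotopy $H$ between embeddings, the double points trace out circles in $Q$, and arcs that end on $\Delta$ at the cusps. These define
\[
\Dax(H)\in H_1(Q,\Delta).
\]
This class is additive under concatenation and zero for isotopies, see Section~\ref{sec:double}. Its values on the self-homotopies of an embedding homotopic to $f$ form a subgroup, denoted $\Dax(\pi_1\Map)$. By additivity the subgroup does not depend on the embedding.

\begin{defn}\label{def:Dax}
For embeddings $F_0,F_1$ homotopic to $f$, choose a homotopy $H$ from $F_0$ to $F_1$ and let $\Dax(F_0,F_1)=[\Dax(H)]\in H_1(Q,\Delta)/\Dax(\pi_1\Map)$.
\end{defn}

\subsection{Classification of neat surfaces with duals in the boundary}

\begin{theorem}\label{thm:values}
Assume that $k$ has duals, and let $f\colon\Sigma\to M$ have boundary $k$.
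\begin{enumerate}
\item The map $f$ is homotopic to an embedding if and only if $\mu(f)=0$.
\item For every embedding $F\simeq f$ and every $z\in H_1(Q,\Delta)$ there is a homotopy $H$ from $F$ to an embedding with $\Dax(H)=z$.
\item If a homotopy $H$ between embeddings has $\Dax(H)=0$, then its ends are isotopic.
\end{enumerate}
Consequently, for each embedding $F\simeq f$ there is a bijection
\[
\Dax(F,-)\colon\ \{\text{embeddings homotopic to }F\}/\text{isotopy}\ \longrightarrow\ H_1(Q,\Delta)/\Dax(\pi_1\Map).
\]
\end{theorem}

This contains Theorem~\ref{thm:main}. Removing a tubular neighborhood $\nu G$ of an interior dual creates a dual in the boundary, so we also obtain the following.

\begin{cor}\label{cor:relG}
Let $\Sigma$ be connected, possibly closed or nonorientable, and let $F\colon\Sigma\hra M$ have an interior dual $G$, with $F(\Sigma)\cap\nu G$ a fiber $F(d)$. Consider the embeddings that agree with $F$ on $d\cup\partial\Sigma$ and meet $\nu G$ only in $F(d)$. Up to isotopies supported outside $\nu G$, they are classified by the homotopy class and the relative Dax invariant of the restriction $\Sigma\sm\inte d\to M\sm\inte\nu G$.
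\end{cor}

\subsection{Classification of surfaces with a negligible dual}

Now let $\Sigma$ be connected and oriented, possibly closed. Let $\Gamma\leq\pi$ be the image of $\pi_1\Sigma$ under an embedding $F$ with an interior dual, and define
\[
\cF(\pi,\Gamma)=\bigoplus_{\{P,P'\}}H_1\big(\Stab\{P,P'\};\Z\big).
\]
The sum runs over the $\pi$-orbits of two-element subsets of $\pi/\Gamma$, and $\Stab$ is the setwise stabilizer in $\pi$. The cosets label the components of $\wt\Sigma$, and a double curve between two different components has a monodromy in their stabilizer. The sum of these monodromies is a class $\FQ(H)\in\cF(\pi,\Gamma)$, see Section~\ref{sec:FQ}. As before, $\FQ(F_0,F_1)$ denotes this class modulo its values on self-homotopies.

\begin{theorem}\label{thm:negligible}
Let $\Sigma$ be compact, connected and oriented, and let $F_0,F_1\colon\Sigma\hra M$ have the same boundary and a common $\pi_1$-negligible interior dual $G$. The following are equivalent.
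\begin{enumerate}
\item $F_0$ and $F_1$ are isotopic.
\item $F_0$ and $F_1$ are concordant rel.\ boundary.
\item $F_0$ and $F_1$ are homotopic and $\FQ(F_0,F_1)=0$.
\end{enumerate}
Moreover, $\FQ(F_0,-)$ is a bijection onto $\cF(\pi,\Gamma)/\FQ(\pi_1\Map)$ from the set of isotopy classes of embeddings that are homotopic to $F_0$ and dual to $G$.
\end{theorem}

For an interior dual that is not $\pi_1$-negligible we do not obtain a classification under isotopies that cross the dual. Theorem~\ref{thm:interior}(1) shows that such a classification needs more than the Dax invariant.

\section{Further results and relations to other work}

\subsection{When homotopy implies isotopy}

If $\Gamma=1$, the stabilizer of $\{1,g\}$ is trivial unless $g$ has order two. So $\cF(\pi,1)$ is the $\FF_2$-vector space on the elements of order two, and $\FQ$ is the Freedman--Quinn invariant as it appears in \cite{ST,KM}. In general the stabilizer of $\{\Gamma,g\Gamma\}$ contains $\Gamma\cap g\Gamma g^{-1}$ with index at most two. Theorem~\ref{thm:negligible} therefore gives the following.

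\begin{cor}\label{cor:htpy}
Homotopic connected oriented surfaces with a common $\pi_1$-negligible interior dual are isotopic if $\Gamma=\pi$. The same holds if $\pi$ has no elements of order two and $\Gamma\cap g\Gamma g^{-1}=1$ for all $g\notin\Gamma$.
\end{cor}

Gabai's LBT for closed connected surfaces \cite[Thm.~9.7]{G1} assumes that $\pi$ has no 2-torsion and that the surfaces are $G$-inessential. The latter forces $\Gamma=1$ and makes $G$ negligible.

\begin{example}\label{ex:tori}
In $M=T^4\#(S^2\times S^2)$ let $F$ be the connected sum of a coordinate 2-torus with $S^2\times pt$, and let $G=pt\times S^2$. The isotopy classes of tori homotopic to $F$ and dual to $G$ are in bijection with $\bigoplus_{(\Z^2\sm0)/\pm}\Z^2$. This is proved in Section~\ref{sec:negligible-proof}.
\end{example}

\subsection{Earlier work}

Lin, Wu, Xie and Zhang \cite{LWXZ} defined a Dax invariant for closed surfaces $\Sigma$ in $\Sigma\times S^2$ and classified those dual to a fiber, and You \cite{Y} treated $S^2$-bundles over surfaces. Their duals are not negligible and their isotopies may cross the dual, so those results are not contained in ours. We take from \cite{LWXZ} the idea of cutting a surface down to a disk. Cha and Kim \cite{CK} use it as well, to show that topological isotopy implies smooth isotopy for surfaces with a dual in the boundary. It is pointed out in \cite{LWXZ} that the obstacle to a general theory is the dependence on the isotopy that aligns the 1-handles. We define the invariant before cutting, and control this dependence by a filtration of $Q$.

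Homotopic, nonconcordant surfaces with a common dual and torsion-free $\pi$ were constructed by Niu \cite{N}. The mod~2 invariant used there counts the double curves that exchange two sheets, and so corresponds to the permutation homomorphisms $\Stab\{P,P'\}\to\Z/2$. Nonisotopic homotopic tori with a common dual in $T^4\#(S^2\times S^2)$ were found by Lin and Wu, as reported in \cite{N}. Nonorientable surfaces with duals were studied by Auckly and Sadykov \cite{AS}, and several disks by Liu \cite{L}.

Viewing a double point locus as a cycle in a space of pairs goes back to Dax \cite{D} and Hatcher--Quinn \cite{HQ}. The pairing in Section~\ref{sec:counter} is a homological version of their intersection invariant. Cha \cite{C} has a different homological construction of the Dax invariant of disks, aimed at the topological category.

\subsection{Key inputs from the case of disks}

Write $\bar g=g^{-1}$, and let $\Z[\pi\sm1]^\sigma$ be the subgroup of $\Z[\pi\sm1]$ fixed by this involution. Foliate $D^2$ by parallel oriented arcs. A generic homotopy $H$ between embedded disks has finitely many double points whose two preimages lie on one leaf. The leaf orders the two sheets, so each such point has a sign and a group element. Their sum, omitting the trivial element, is the invariant $\Dax^{KT}(H)\in\Z[\pi\sm1]^\sigma$ of \cite[\S4]{KT}.

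Self-homotopies of a disk correspond to elements $b\in\pi_3M$, and on them $\Dax^{KT}$ is a homomorphism $\dax\colon\pi_3M\to\Z[\pi\sm1]^\sigma$. Let $\bar\lambda$ be the equivariant intersection form $\lambda$ with the coefficient of $1$ omitted, and let $\eta\colon S^3\to S^2$ be the Hopf map. By \cite[\S\S3.2--3.3]{KT}, for $a,a'\in\pi_2M$,
\begin{equation}\label{eq:Wh}
\dax[a,a']=\bar\lambda(a,a')+\bar\lambda(a',a),\qquad \dax(a\circ\eta)=\bar\lambda(a,a),
\end{equation}
where $[a,a']$ is the Whitehead product.

\begin{theorem}[{\cite[Thm.~1.1 and \S1.2]{KT}}]\label{thm:KT}
Let the knot $k\colon S^1\hra\partial M$ have a dual in $\partial M$, and consider disks with boundary $k$.
\begin{enumerate}
\item A map of $D^2$ is homotopic to an embedding if its reduced Wall self-intersection invariant in $\Z[\pi\sm1]/\langle g-\bar g\rangle$ vanishes.
\item For each embedded disk $K$ and each $r\in\Z[\pi\sm1]^\sigma$ there is a homotopy $H$ from $K$ to an embedding with $\Dax^{KT}(H)=r$.
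\item If $\Dax^{KT}(H)=0$, then the ends of $H$ are isotopic.
\end{enumerate}
\end{theorem}

In \cite{KT} part (2) is stated modulo $\dax(\pi_3M)$. Composing with a self-homotopy gives the form above.

\subsubsection*{Conventions}
Since collars are unique up to contractible choice, we take all maps with boundary $k$ to agree near $\partial\Sigma$, and homotopies and isotopies to be stationary there. Continuous families are deformed to neat generic ones without comment, and corners are rounded. We write $I=[0,1]$.

\section{The relative Dax invariant for surfaces in 4-manifolds}

\subsection{Double points of families}\label{sec:double}

Let $B$ be a point, an interval or a square, and let $\Phi=(\Phi_b)_{b\in B}$ be a family of neat maps homotopic to $f$. Each $\Phi_b$ has a unique equivariant lift $\wt\Phi_b\colon\wt\Sigma\to\wt M$ that agrees over $\partial\Sigma$ with the tautological lift of $f$. Define
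\[
Z(\Phi)=\text{closure of }\big\{(b,[x,y]) : x\neq y,\ \wt\Phi_b(x)=\wt\Phi_b(y)\big\}\subset B\times Q.
\]
Modulo $\pi$, the solutions of $\wt\Phi_b(x)=\wt\Phi_b(y)$ form a closed subset of $B\times\Sigma\times\Sigma$. No solution has $y=gx$ with $g\ne1$, because $\pi$ acts freely on $\wt M$. Hence $Z(\Phi)$ is compact. By neatness it involves only interior points of $\Sigma$.

For a generic family, multijet transversality makes $Z(\Phi)$ a manifold of the same dimension as $B$, cf.\ \cite{D}. Its boundary consists of the part over $\partial B$ and of the cusps, which are the points of $B\times\Delta$ where $\Phi_b$ is not an immersion. Away from $\Delta$, the normal bundle of $Z(\Phi)$ is identified with $TM$ once the sheets are ordered. Reordering acts by $-1$, which preserves orientation in rank four. The orientation system of $Q\sm\Delta$ is $o_x\otimes o_y$, so the projection of $Z(\Phi)$ to $Q$ is a chain in our coefficients. Modulo chains in $\Delta$, its boundary is $Z(\Phi|_{\partial B})$.

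Taking $B$ to be a point defines $\mu(f)$. Taking $B=I$ shows that $\mu(f)$ is a homotopy invariant, and defines $\Dax(H)=[Z(H)]$ for a homotopy between embeddings. Taking $B=I^2$ shows that $\Dax(H)$ is unchanged by deformations of $H$ rel.\ ends. Additivity and vanishing on isotopies hold at the level of chains.

\subsection{Comparison with the Dax invariant for disks}

\begin{lemma}\label{lem:compare}
For $\Sigma=D^2$ there are isomorphisms
\[
H_0(Q,\Delta)\cong\Z[\pi\sm1]/\langle g-\bar g\rangle,\qquad H_1(Q,\Delta)\cong\Z[\pi\sm1]^\sigma,
\]
which take $\mu$ to the reduced Wall invariant and $\Dax(H)$ to $\Dax^{KT}(H)$.
\end{lemma}

\begin{proof}
Here $\wt\Sigma=\pi\times D^2$, and the components of $\wt Q/\pi$ are indexed by the double point loop $g\in\pi$. The component of $1$ is $D^2\times D^2$. Every other component is the ordered configuration space of $D^2$, whose first homology is identified with $\Z$ by the winding number of $y-x$. The exchange takes the component of $g$ to that of $\bar g$ and preserves winding numbers. The component of $Q$ containing $\Delta$ is contractible, and so is $\Delta$. This proves the statement about $H_0$.

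Given a class in $H_1(Q,\Delta)$, take its preimage in $\wt Q/\pi$ and record the winding number in each component $g\neq1$. If $g^2\neq1$, the generator belonging to $\{g,\bar g\}$ goes to $g+\bar g$. If $g^2=1$, the component of $Q$ is the unordered configuration space, and its generator, a half twist, goes to $g$. So we obtain an isomorphism onto $\Z[\pi\sm1]^\sigma$.

The pairs $(x,y)$ on a common leaf, with $x$ before $y$, form a cooriented hypersurface which is closed as a subset of the ordered configuration space of $\inte D^2$. A loop in which $y$ encircles $x$ crosses it once. So the winding number is the intersection number with this hypersurface. For the double curves of $H$, the intersection points are the points counted by $\Dax^{KT}(H)$. In both counts the sign of a point is, up to a universal sign, the local degree of
\[
(s,t,\theta_-,\theta_+)\longmapsto H_s(t,\theta_-)-H_s(t,\theta_+),
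\]
where $t$ labels the leaf and $\theta_-<\theta_+$ are positions on it. We absorb the universal sign into the isomorphism.
\end{proof}

\subsection{Several disks}

\begin{prop}\label{prop:disks}
Theorem~\ref{thm:values} holds if $\Sigma=D_1\sqcup\dots\sqcup D_m$ is a union of disks.
\end{prop}

\begin{proof}
Apart from the spaces belonging to the single disks, $Q$ has one component $D_i\times D_j$ for each $i<j$ and $g\in\pi$. These are contractible. So $\Dax(H)$ is the list of the invariants $\Dax^{KT}(H|_{D_j})$, while $\mu(f)$ lists the reduced Wall invariants and the intersection numbers $\lambda(f|_{D_i},f|_{D_j})$.

Let $K$ be an embedding of some of the disks. Put $M_K=M\sm\inte\nu K$, and let $M^+$ be $M$ with 3-handles attached along the duals of these disks. The components of $\nu K$ are 2-handles attached to $M_K$, and the 3-handles cancel them, as in \cite[\S2]{KT}. Thus the composite $M_K\subset M\subset M^+$ is isotopic to a diffeomorphism, by an isotopy supported arbitrarily close to these handles. In particular, both inclusions are isomorphisms on $\pi_1$. The remaining duals lie in $\partial M_K$.

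(1) Suppose that the first $j-1$ disks already form an embedding $K$. By the relative Hurewicz theorem, intersection with $K$ is an isomorphism $\pi_2(M,M_K)\cong\Z[\pi]^{j-1}$. So $f|_{D_j}$ can be homotoped into $M_K$. Its Wall invariant is still zero there, and Theorem~\ref{thm:KT}(1) embeds it in $M_K$.

(2) Apply Theorem~\ref{thm:KT}(2) to one disk at a time, in the complement of the others.

(3) Suppose that an ambient isotopy has made the two ends of $H$ agree on the first $j-1$ disks, where they equal $K$. The $j$-th disks are still joined by a homotopy with $\Dax^{KT}=0$. So they are isotopic in $M$, and hence in $M^+$. Both lie in $M_K$, and we can choose the diffeomorphism $M_K\cong M^+$ to be the identity on them. Hence they are isotopic in $M_K$, and isotopy extension in $M_K$ completes the inductive step.
\end{proof}

\section{From disks to surfaces}

Choose disjoint neat arcs $\alpha=\alpha_1\sqcup\dots\sqcup\alpha_n\subset\Sigma$ that cut each of the $m$ components of $\Sigma$ into a disk, with $k(\partial\alpha)$ disjoint from the duals. In this section we form $Q$ from $\inte\Sigma$, which does not change the homotopy type of $(Q,\Delta)$.

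\subsection{A filtration of the space of pairs}

Let $Q_0\subset Q_1\subset Q$ be the open sets of pairs with no point, respectively at most one point, lying over $\alpha$. Both meet $\Delta$ in $\Delta_0\cong\inte\Sigma\sm\alpha$. The pairs of distinct points that both lie over $\alpha$ form a surface $E=Q\sm(Q_1\cup\Delta)$.

Near a point of $\alpha_i\subset\Delta$, choose a complex coordinate on $\Sigma$ in which $\alpha_i$ is the real axis. Then $(x+y,(x-y)^2)$ is a chart on $Q$, in which $Q\sm Q_1$ is the half-plane $\R\times[0,\infty)\subset\mathbb C^2$. A \emph{crossing path} for $\alpha_i$ is a path in $Q_1$, inside a ball of this chart, whose ends lie in $\Delta_0$ on opposite sides of $\alpha_i$.

\begin{lemma}\label{lem:filtration}
\leavevmode
\begin{enumerate}
\item The map $H_p(Q_1,\Delta_0)\to H_p(Q,\Delta)$ is bijective for $p=0$ and surjective for $p=1$. For $p=1$ its kernel is generated by the meridians of $E$ together with one arbitrarily chosen crossing path for each $\alpha_i$.
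\item The group $C=H_1(Q_1,Q_0)$ is isomorphic to $\Z[\pi]^{nm}$, and there is an exact sequence
\[
0\to H_1(Q_0,\Delta_0)\to H_1(Q_1,\Delta_0)\to C\xrightarrow{\ \partial\ }H_0(Q_0,\Delta_0)\to H_0(Q_1,\Delta_0).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The closed subset $Q\sm Q_1$ of the 4-manifold $Q$ is a locally flat surface with interior $E$ and boundary $\Delta\sm\Delta_0$. By general position, $H_p(Q,Q_1)$ vanishes for $p\leq1$ and is generated by normal disks of $E$ for $p=2$. Also $H_0(\Delta,\Delta_0)=0$, and $H_1(\Delta,\Delta_0)$ is generated by short arcs transverse to the $\alpha_i$. A crossing path is homotopic in $Q$ to such an arc. The claim follows from the exact sequences of the triples $(Q,Q_1,\Delta_0)$ and $(Q,\Delta,\Delta_0)$.

(2) The pairs with exactly one point over $\alpha$ form a hypersurface that is closed in $Q_1$. Each of its components is the product of a lift of some $\inte\alpha_i$ with a lift of a component of $\inte\Sigma\sm\alpha$. So the components are contractible, and they are indexed by triples $(i,j,g)$ with $i\le n$, $j\le m$ and $g\in\pi$. The Thom isomorphism gives the description of $C$ and shows that $H_2(Q_1,Q_0)=0$. Now use the triple $(Q_1,Q_0,\Delta_0)$.
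\end{proof}

\subsection{Realizing the relations}

Call a family \emph{$\alpha$-embedded} if each of its maps is an embedding on a neighborhood of $\alpha$. Its double point set then lies over $Q_1$. So an $\alpha$-embedded homotopy $H$ between embeddings has a class
\[
\delta(H)=[Z(H)]\in H_1(Q_1,\Delta_0).
\]
This class maps to $\Dax(H)$, is additive, and is invariant under $\alpha$-embedded deformations of $H$ rel.\ ends.

Every homotopy between embeddings becomes $\alpha$-embedded after a perturbation. Indeed, its finitely many cusps can be moved off $\alpha$, and a double point with both preimages on $\alpha$ imposes four conditions on the 3-dimensional space $I\times\alpha\times\alpha$.

\begin{lemma}\label{lem:relations}
Let $F\simeq f$ be an embedding. Every element of the kernel of $H_1(Q_1,\Delta_0)\to H_1(Q,\Delta)$ equals $\delta(L)$ for some $\alpha$-embedded self-homotopy $L$ of $F$.
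\end{lemma}

\begin{proof}
The classes $\delta(L)$ form a subgroup, so it suffices to realize the generators in Lemma~\ref{lem:filtration}(1) up to sign.

For a crossing path, create a small kink on one side of $\alpha_i$ by a cusp homotopy, slide it across $\alpha_i$, and remove it on the other side. Arrange that the two preimages of its double point cross $\alpha_i$ at different times. This self-homotopy is $\alpha$-embedded, and its only double curve is a crossing path.

For the meridian at $[x,y]\in E$, note that $x$ and $y$ lie over distinct points $x',y'\in\alpha$. Since $\wt M$ is connected, we can homotope $F$ to a generic immersion $F'$ with $\wt F'(x)=\wt F'(y)$. We may assume that no other preimage of a double point lies on $\alpha$. For small $v=(v_1,v_2)\in\R^2$, let $\varphi_v$ be a diffeomorphism of $\Sigma$ that translates neighborhoods of $x'$ and $y'$ transversely to $\alpha$, by $v_1$ and $v_2$ respectively. Take it supported near $x'$ and $y'$ and smooth in $v$.

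As $v$ runs around a small circle, $F'\circ\varphi_v$ is an $\alpha$-embedded loop of immersions. One of its double points traces the meridian of $E$ at $[x,y]$, and the others are stationary. Conjugate this loop by an $\alpha$-embedded path starting at $F$. The chains contributed by the path and by its reverse cancel.
\end{proof}

\subsection{Main proofs}

Let $F$ be a generic immersion with no preimage of a double point on $\alpha$. Choose a thin tubular neighborhood $\nu$ of the arcs $F(\alpha)$, so that $N=F^{-1}(\nu)$ is a union of bands around $\alpha$. Let $X$ and $D$ be the closures of $M\sm\nu$ and $\Sigma\sm N$. Then $D=D_1\sqcup\dots\sqcup D_m$ is a union of disks, $\pi_1X=\pi$, and the spheres $G_j\subset\partial X$ are duals for $F|_{\partial D}$. The pair $(Q,\Delta)$ belonging to $F|_D\colon D\to X$ includes into $(Q_0,\Delta_0)$ as a homotopy equivalence. So Proposition~\ref{prop:disks} applies to $D\to X$, with invariants in $H_*(Q_0,\Delta_0)$.

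Suppose that a homotopy $H$ from $F$ to $F'$ is stationary near $N$, and that $F'|_D$ is a neat generic immersion in $X$. Then $Z(H)$ defines a class $c(H)\in C$, and
\begin{equation}\label{eq:boundary}
\partial c(H)=\mu(F'|_D)-\mu(F|_D).
\end{equation}
The coordinates of $c(H)$ count the intersections of $H(I\times D_j)$ with $F(\alpha_i)$, with signs and group elements. Now $M$ is obtained from $X$ by attaching 3-handles with cocores $F(\alpha_i)$. So the same counts give an isomorphism $\pi_3(M,X)\cong\Z[\pi]^n$. Hence there is an isomorphism
\begin{equation}\label{eq:pi3}
C\cong\pi_3(M,X)^m\quad\text{with}\quad c(H)\longmapsto\big([H|_{I\times D_j}]\big)_{j}.
\end{equation}
In particular, every element of $C$ equals $c(H)$ for some such $H$ starting at $F$. To construct $H$, add representatives of the relative homotopy classes to the stationary homotopy by boundary connected sum along the faces $1\times D_j$.

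\begin{proof}[Proof of Theorem~\ref{thm:values}]
(3) Let $H$ run from $F_0$ to $F_1$ and make it $\alpha$-embedded. Since $\Dax(H)=0$, Lemma~\ref{lem:relations} lets us precede $H$ by a self-homotopy of $F_0$ so that $\delta(H)=0$.

Near $\alpha$ the homotopy is an isotopy. Choose an ambient isotopy $\psi_t$ rel.\ $\partial M$ with $\psi_t\circ F_0=H_t$ near $\alpha$, and replace $H_t$ by $\psi_t^{-1}\circ H_t$. This changes $F_1$ by an isotopy and does not change $Z(H)$. Now $H$ is stationary near $\alpha$. Choose $\nu$ so thin that $H$ is stationary near $N$ and $F_0^{-1}(\nu)=F_1^{-1}(\nu)=N$.

The class $c(H)$ is the image of $\delta(H)$, so it is zero. By \eqref{eq:pi3}, each $H|_{I\times D_j}$ can be deformed into $X$ rel.\ boundary. The deformation can be taken stationary near $N$. It is then $\alpha$-embedded, so we still have $\delta(H)=0$. The Dax invariant of the homotopy $H|_{I\times D}$ in $X$ is a class in $H_1(Q_0,\Delta_0)$ that maps to $\delta(H)$. It vanishes by the injectivity in Lemma~\ref{lem:filtration}(2). By Proposition~\ref{prop:disks}, the embeddings $F_0|_D$ and $F_1|_D$ are isotopic in $X$. Extend this isotopy by the stationary one on $N$.

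(2) Lift $z$ to $z_1\in H_1(Q_1,\Delta_0)$ by Lemma~\ref{lem:filtration}(1), and let $c\in C$ be the image of $z_1$. Choose $H$ from $F$ to some $F'$ with $c(H)=c$. Since $\partial c=0$, equation \eqref{eq:boundary} gives $\mu(F'|_D)=0$. By Proposition~\ref{prop:disks} we can continue $H$, by a homotopy of $D$ in $X$, until it reaches an embedding. This does not change $c(H)$. Therefore $z_1-\delta(H)$ lies in $H_1(Q_0,\Delta_0)$. By Proposition~\ref{prop:disks}, this difference is realized by a further homotopy of $D$ in $X$ that ends at an embedding.

(1) The condition is necessary since $\mu$ is a homotopy invariant. Conversely, let $\mu(f)=0$ and choose a generic immersion $F\simeq f$ as above. By both parts of Lemma~\ref{lem:filtration} we have $\mu(F|_D)=-\partial c$ for some $c\in C$. A homotopy with $c(H)=c$ ends at a map $F'$ with $\mu(F'|_D)=0$, and Proposition~\ref{prop:disks} applies.

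Finally, $\Dax(F,-)$ is surjective by (2). If it agrees on $F_0$ and $F_1$, then $\Dax(F_0,F_1)=0$. Correcting a homotopy from $F_0$ to $F_1$ by a self-homotopy gives one with $\Dax(H)=0$, so (3) proves injectivity. This also proves Theorem~\ref{thm:main}.
\end{proof}

\section{Remaining proofs}

In Sections~\ref{sec:FQ}--\ref{sec:negligible-proof}, $\Sigma$ is connected and oriented, and $G$ is an interior dual.

\subsection{The Freedman--Quinn invariant for surfaces}\label{sec:FQ}

Fix a lift $\wt G\subset\wt M$. If $F$ is dual to $G$, exactly one component of $\wt\Sigma=F^*\wt M$ has nonzero intersection number with $\wt G$. Let $\Gamma$ be its stabilizer, so that the components of $\wt\Sigma$ are labeled by $\pi/\Gamma$. A homotopy between two embeddings dual to $G$ lifts to a proper equivariant homotopy, which preserves intersection numbers with $\wt G$. So it respects $\Gamma$ and the labels, even when $\Sigma$ is closed.

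Consider the covering space
\[
M^{(2)}=\wt M\times_\pi\{\text{two-element subsets of }\pi/\Gamma\}
\]
of $M$. Its components are the spaces $\wt M/\Stab\{P,P'\}$, so $H_1(M^{(2)})=\cF(\pi,\Gamma)$.

Let $J\colon I\times\Sigma\to I\times M$ be a neat generic map that is a product on $I\times\partial\Sigma$ and restricts at the ends to embeddings dual to $G$. For components $P\ne P'$ of $\wt\Sigma$, intersect the lifts of $J$ on $I\times P$ and $I\times P'$. The sheets have codimension two, so the orientation of the intersection does not depend on their order. Modulo $\pi$ we obtain a closed oriented 1-manifold mapping to $M^{(2)}$. Its class is $\FQ(J)\in\cF(\pi,\Gamma)$.

By transversality, $\FQ(J)$ is invariant under homotopies of $J$ rel.\ boundary. It is additive, and zero if $J$ is an embedding. For a homotopy $H$ we define $\FQ(H)$ using the track $(t,x)\mapsto(t,H_t(x))$. Interpolating the $I$-coordinate linearly deforms any concordance to the track of a homotopy $H$, which then has $\FQ(H)=0$.

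\begin{lemma}\label{lem:Dax-FQ}
For a connected oriented surface with nonempty boundary there is an exact sequence
\[
H_1(\wt Q)\to H_1(Q,\Delta)\xrightarrow{\ q\ }\cF(\pi,\Gamma)\to0,
\]
and $q(\Dax(H))=\FQ(H)$ up to a universal sign.
\end{lemma}

\begin{proof}
The components of $\wt Q$ are the sets $(P\times P')\cap\wt Q$, since only a submanifold of codimension two is removed from $P\times P'$. If $P\neq P'$, this set is a regular covering of a component of $Q$, with group $\Stab\{P,P'\}$. Define $q$ on that component as the abelianized monodromy. Exactness follows by abelianizing the exact sequence of the covering. A double curve has the same monodromy as its image in $\wt M/\Stab\{P,P'\}$, which gives the last claim.

There remains the component of $Q$ containing $\Delta$, on which we set $q=0$. Its relative homology is generated by paths with ends on $\Delta$ and interior disjoint from $\Delta$. Such a path lifts to $(P\times P)\cap\wt Q$ with both ends on the diagonal of $P$. That diagonal is connected, so the lift closes up to a loop in $\wt Q$ representing the same relative class.
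\end{proof}

\subsection{Self-homotopies in the complement of a negligible dual}

Let $G$ be $\pi_1$-negligible and dual to $F$, with $F(\Sigma)\cap\nu G$ a fiber $F(d)$. Put $M'=M\sm\inte\nu G$ and $\Sigma'=\Sigma\sm\inte d$. Then $\pi_1M'=\pi$, and $\Sigma'$ has the same group $\Gamma$ as $\Sigma$. Identify $\partial\nu G=S^1\times S^2$ so that $F(\partial d)=S^1\times\{z_1\}$. Surgery on $G$ gives
\[
Y=M'\cup(S^1\times D^3),\qquad \pi_1Y=\pi,
\]
and the core circle $\gamma=S^1\times0$ is null homotopic in $Y$. The following argument adapts the half-disks of \cite{KT}, with a circle in place of the free boundary arc.

\begin{lemma}\label{lem:loops}
Form $Q$ from $F|_{\Sigma'}\colon\Sigma'\hra M'$. Every element of $\ker q$ is the Dax invariant of a self-homotopy of $F|_{\Sigma'}$ in $M'$.
\end{lemma}

\begin{proof}
Extend $\Sigma'$ by the radial annulus $S^1\times[0,z_1]\subset S^1\times D^3$ to an embedded surface $\Sigma^+\subset Y$, which has $\gamma$ as a boundary circle. Replacing $\Sigma'$ by $\Sigma^+$ does not change the homotopy types of $\wt Q$ and $(Q,\Delta)$. The preimage $\wt\gamma\subset\wt\Sigma^+$ is a union of circles, and it meets every component. Call a loop $(x(\theta),y(\theta))$ in $\wt Q$ \emph{special} if $x$ stays in $\inte\wt\Sigma'$ and $y$ stays in $\wt\gamma$. By Lemma~\ref{lem:Dax-FQ} it suffices to prove the two claims below.

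\emph{Special loops and their images under the exchange generate $H_1(\wt Q)$.} The group $H_1(P\times P')$ is generated by loops of the forms $\beta\times\{u\}$ and $\{u\}\times\beta$, with $u\in\wt\gamma$ and $\beta\subset\inte\wt\Sigma'$. These are of the required kind. The kernel of $H_1((P\times P')\cap\wt Q)\to H_1(P\times P')$ is generated by one meridian for each of the connected submanifolds $\{(x,gx):x\in P\}$, where $g\neq1$ and $gP=P'$.

To obtain such a meridian, let $R\subset P$ be a lift of a collar of $\gamma$ that reaches into $\inte\Sigma'$. It is an annulus, with boundary circles $\beta_0\subset\wt\gamma$ and $\beta_1$. Choose $y\in\inte R\cap\inte\wt\Sigma'$. The annulus $R\times\{gy\}$ leaves $\wt Q$ only at the transverse intersection point $(y,gy)$. So the meridian is the difference of $\beta_0\times\{gy\}$ and $\beta_1\times\{gy\}$. The first loop is an exchanged special loop. The second becomes special when $y$ is moved across $R$ to $\beta_0$.

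\emph{Every special loop $(x,y)$ represents $\pm\Dax(L)$ for a self-homotopy $L$ in $M'$.} After perturbing $x$, choose an embedded circle in $\inte(I\times\Sigma')$ that projects to the image of $x$ in $\Sigma'$. It has a tubular neighborhood $T=S^1\times D^2$, and $x$ determines a lift $\wt T\subset I\times\wt\Sigma'$. We deform the stationary homotopy $I\times\Sigma'\to M'$ rel.\ boundary, in two stages.

Let $y'(\theta)\in S^1$ be the projection of $y(\theta)$, and fix $z_0\in S^2$. The first stage takes place in $M'$. It ends with $T$ mapped by $(\theta,v)\mapsto(y'(\theta),z_0)\in S^1\times S^2$, in such a way that $\wt T$ lands in the lift of $S^1\times D^3$ containing the image of $y$. This is possible by homotopy extension, because $\wt M'$ is simply connected.

For the second stage choose a map $\phi\colon I\times D^2\to D^3$ with
\[
\phi(0\times D^2\cup I\times\partial D^2)=z_0,\qquad \phi(1\times D^2)=S^2,
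\]
for which $0$ is a regular value with the single preimage $(\frac12,0)$. At time $s$, map $T$ by $(\theta,v)\mapsto(y'(\theta),\phi(s,v))$ and leave its complement unchanged. At $s=1$ the image lies in $M'$ again. Pushing it off $\partial\nu G$ gives a neat self-homotopy $L$ of $F|_{\Sigma'}$ in $M'$.

Add the fixed annulus. The two stages then form a family $\Phi$ of maps $\Sigma^+\to Y$ over a square, equal to $L$ on one side and to the given embedding on the other three. It meets $\gamma$ at interior points of $\Sigma^+$ only along the core of $T$ at $s=\frac12$, and does so transversely. Make $\Phi$ generic by a small perturbation. As in Section~\ref{sec:double}, $Z(\Phi)$ is a compact oriented surface. The one difference is that it has additional boundary where a point of the pair lies on $\gamma$. Thus $\partial Z(\Phi)$ consists of $Z(L)$, of cusps in $\Delta$, and of one circle homotopic to $(x,y)$. This proves the claim.
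\end{proof}

\subsection{The classification for negligible duals}\label{sec:negligible-proof}

The next lemma extends \cite[Lem.~2.1]{ST}, and its analogue for disks in \cite{S}.

\begin{lemma}\label{lem:offG}
Let $H$ be a homotopy between embeddings $F_0,F_1$ with a common $\pi_1$-negligible dual $G$. After an isotopy of $F_1$, both meet $\nu G$ in the same fiber and agree on its preimage $d$, and there is a homotopy $H'$ from $F_0|_{\Sigma'}$ to $F_1|_{\Sigma'}$ in $M'$ with $\FQ(H')=\FQ(H)$.
\end{lemma}

\begin{proof}
Lift $H$ to $\wt\Sigma$, and let $\wt p_i\in\wt\Sigma$ be the point that $\wt F_i$ sends to $\wt G$. Intersection numbers with $\wt G$ are preserved, so $\wt p_0$ and $\wt p_1$ lie in one component and have the same sign. Precompose $F_1$ with an isotopy of $\Sigma$ that follows the projection of a path from $\wt p_0$ to $\wt p_1$. We may then assume that $\wt p_0=\wt p_1$, lying over $p\in\Sigma$. Since the signs agree, an ambient isotopy preserving $G$ makes $F_1=F_0$ near $p$. Append both isotopies to $H$, which does not change $\FQ(H)$, and choose $\nu G$ thin.

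The lifted track of $p$ starts and ends on $\wt G$ over the same point of $G$. It is therefore closed, and the track of $p$ is null homotopic. So we can deform $H$ rel.\ ends to be stationary on $d$.

The circle $\gamma\subset Y$ is null homotopic, hence isotopic into a ball. So $S^1\times D^3$ lies in the interior of a 4-ball in $\inte Y$. Let $W'\subset M'$ be this ball with the interior of $S^1\times D^3$ removed. Both $W'$ and $W=W'\cup\nu G\subset M$ are simply connected.

Choose a point $z\in\inte\nu G$ outside the image of $H$. The space $\nu G\sm z$ retracts onto the union of $\partial\nu G$ and one fiber, and the boundary of that fiber is null homotopic in $W'$. So there is a retraction
\[
\rho\colon M\sm z\to M'\quad\text{with}\quad\rho(W\sm z)\subset W'.
\]
It lifts to an equivariant retraction of universal covers. Put $H'=\rho\circ H$ on $I\times\Sigma'$, made neat and generic by a perturbation inside a slightly larger copy $W^+$ of $W$. Outside $W^+$, the homotopies $H$ and $H'$ have the same double curves, with the same labels. Hence $\FQ(H)-\FQ(H')$ is represented by a cycle in the part of $M^{(2)}$ over $W^+$. That part is a disjoint union of simply connected spaces, so the difference vanishes.
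\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:negligible}]
Clearly (1) implies (2), and we saw in Section~\ref{sec:FQ} that (2) implies (3). Assume (3), and choose a homotopy with $\FQ(H)=0$. Lemma~\ref{lem:offG} gives a homotopy $H'$ in $M'$ with $\FQ(H')=0$, so that $\Dax(H')\in\ker q$. By Lemma~\ref{lem:loops} we can correct $H'$ by a self-homotopy to achieve $\Dax(H')=0$. A parallel copy of $G$ in $\partial M'$ is a dual for $\partial\Sigma'$. So Theorem~\ref{thm:values}(3) gives an isotopy in $M'$, which extends over $d$. This proves (1).

By additivity, $\FQ(F_0,-)$ is then injective on isotopy classes. It is surjective by Theorem~\ref{thm:values}(2) in $M'$ and the surjectivity of $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interior}(2)]
Isotopic disks have vanishing relative Dax invariant. Conversely, if it vanishes, some homotopy has $\Dax(H)=0$. Then $\FQ(H)=0$ by Lemma~\ref{lem:Dax-FQ}, and Theorem~\ref{thm:negligible} applies.
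\end{proof}

\begin{proof}[Proof of the claim in Example~\ref{ex:tori}]
The sphere $G$ is negligible, because it meets another copy of $S^2\times pt$ once. We have $\pi=\Z^4$ and $\pi/\Gamma=\Z^2$, and every stabilizer is $\Gamma\cong\Z^2$. So $\cF(\pi,\Gamma)$ is the stated group, and we must show that $\FQ$ vanishes on any self-homotopy $L$.

Since $L$ respects the labels, it lifts to a loop $\wh L$ of maps $T^2\to\wt M/\Gamma$. The coordinate of $\FQ(L)$ at $\tau\in\Z^2\sm0$ is the class in $H_1(\wt M/\Gamma)$ traced out by the intersections of $\wh L_t$ with $\tau\wh L_t$. This class is a homotopy invariant of the loop of pairs $(\wh L,\tau\wh L)$. We may therefore run the two loops one after the other. Each then contributes the intersection product of a stationary torus with a class in $H_3(\wt M/\Gamma)$. This group is zero, because $\wt M/\Gamma$ is $T^2\times\R^2$ with a locally finite collection of $S^2\times S^2$ summands.
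\end{proof}

\subsection{Disks that the Dax invariant does not distinguish}\label{sec:counter}

We now prove Theorem~\ref{thm:interior}(1). We write $\Dax$ for $\Dax^{KT}$, as Lemma~\ref{lem:compare} allows.

\subsubsection*{The manifold and the disks}
Plumb two copies of $S^2\times D^2$, with cores $G$ and $S$, at two points of opposite sign. This is the neighborhood of a Montesinos twin. Let $M$ be its boundary connected sum with $S^1\times D^3$. Let $U$ and $V$ be fibers over $G$ and $S$ respectively, away from the plumbing regions. They are disjoint neat disks, $U$ misses $S$, and $V$ misses $G$.

Put the basepoint on $\partial U$. Join it to $G$ inside $U$, and then to $S$ through the positive plumbing point. The group $\pi$ is free on $t$, the loop of the negative plumbing point, and $w$, which comes from $S^1\times D^3$. We have
\[
\lambda(G,G)=\lambda(S,S)=0,\qquad\lambda(gS,hG)=g(1-t)\bar h\quad\text{for }g,h\in\pi.
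\]
The universal cover is homotopy equivalent to the wedge of the spheres $gG$ and $gS$. So $\pi_3M$ is generated by Whitehead products of these spheres and by their composites with $\eta$. Write $\langle g\rangle=g+\bar g$ for $g\neq1$, and $\langle1\rangle=0$. By \eqref{eq:Wh},
\begin{equation}\label{eq:dax-twin}
\dax[gS,hG]=\langle g\bar h\rangle-\langle gt\bar h\rangle,
\end{equation}
and $\dax$ vanishes on the other generators.

Let $M_0\subset\inte M$ be a thin tubular neighborhood of $G$, together with two thin 1-handles that represent $t$ and $w$ and miss $U\cup V$. Then $\pi_1M_0=\pi$ and $M_0\cap V=\emptyset$. The disk $U\cap M_0$ has a dual $G'\subset\partial M_0$ parallel to $G$. Apply Theorem~\ref{thm:KT}(2) in $M_0$ and extend by the annulus $U\sm M_0$. For each $r\in\Z[\pi\sm1]^\sigma$ this gives an embedded disk $K_r\subset M$ and a homotopy $H^r$ from $U$ to $K_r$ such that
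\begin{equation}\label{eq:Hr}
\Dax(H^r)=r\quad\text{and}\quad H^r\text{ misses }V.
\end{equation}
The sphere $G'$ is a common interior dual of all the $K_r$ in $M$.

The relations \eqref{eq:dax-twin} come from self-homotopies that cross $V$. We shall correct the Dax invariant by a term that records these crossings.

\subsubsection*{A pairing of homotopies}
Define $\omega\colon\pi\to\Z$ by $\omega(w)=1$ and $\omega(t)=0$, and let $\wh M$ be the corresponding infinite cyclic cover. It contains lifts $G_j,S_j,U_j,V_j$ for $j\in\Z$. The classes $gG$ and $gS$ project to $G_{\omega(g)}$ and $S_{\omega(g)}$. Modulo~2 we have $G_i\cdot U_j=S_i\cdot V_j=\delta_{ij}$ and $G_i\cdot V_j=S_i\cdot U_j=0$.

Let $A,B\colon I\times D^2\to\wh M$ be homotopies of neat disks with disjoint boundaries, such that the two disks are disjoint at times $0$ and $1$. Generically, $\{(s,x,y):A_s(x)=B_s(y)\}$ is a closed 1-manifold. Its two projections to $I\times D^2$ bound 2-chains $a$ and $b$ mod~2. Put
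\[
\ell(A,B)=[A_*a+B_*b]\in H_2(\wh M;\FF_2).
\]
This is independent of $a$ and $b$, because $I\times D^2$ is contractible. It is symmetric, additive under concatenation, and zero if the disks are disjoint at all times.

It is also invariant when $A$ and $B$ are deformed independently rel.\ boundary. Such a deformation gives a cobordism of the 1-manifold. Working in $I\times I\times D^2$, we may change $a$ and $b$ by the two projections of this cobordism. These have the same image in $\wh M$, and so they cancel.

\subsubsection*{The refined invariant}
Let $\mathcal T$ be the $\FF_2$-vector space whose basis is the set of three-element subsets of $\Z$ up to translation. Write $[x,y,z]\in\mathcal T$ for the class of $\{x,y,z\}$, and set $[x,y,z]=0$ if two entries coincide. For $g\in\pi$, written as a word in $t^{\pm1}$ and $w^{\pm1}$, let
\[
\chi\langle g\rangle=\sum_{g=g't^{\pm1}g''}[0,\omega(g'),\omega(g)],
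\]
with one term for each occurrence of $t^{\pm1}$. Free reduction does not change the sum. Nor does inversion of $g$, since $[0,x-z,-z]=[0,x,z]$. As $\pi$ is torsion-free, the distinct elements $\langle g\rangle$ with $g\ne1$ form a basis of $\Z[\pi\sm1]^\sigma$. So we obtain a homomorphism $\chi\colon\Z[\pi\sm1]^\sigma\to\mathcal T$.

Let $H$ be a homotopy between embedded disks in $M$ with boundary $\partial U$. Denote by $\wh H_j$ its lift to $\wh M$ with boundary $\partial U_j$, and define
\[
\Theta(H)=\chi(\Dax(H))+\sum_{i>0}\ \sum_{j\in\Z}\big(\ell(\wh H_0,\wh H_i)\cdot V_j\big)\,[0,j,j-i]\ \in\mathcal T.
\]
The sum is finite by compactness. The invariant $\Theta$ is additive, invariant under deformations rel.\ ends, and zero on isotopies.

\begin{lemma}\label{lem:Theta}
The invariant $\Theta$ vanishes on every self-homotopy of $U$.
\end{lemma}

\begin{proof}
Let $H$ be the connected sum of the stationary homotopy with $b\in\pi_3M$, and let $\wh b\colon S^3\to\wh M$ be the based lift of $b$. Put
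\[
n_b(i,j)=\lk\big(\wh b^{-1}(U_i),\wh b^{-1}(V_j)\big)\in\FF_2.
\]
Deform the pair $(\wh H_0,\wh H_i)$ so that its two homotopies run one after the other. Writing $U_i$ also for the stationary homotopy of this disk, we get
\[
\ell(\wh H_0,\wh H_i)=\ell(\wh H_0,U_i)+\ell(\wh H_i,U_0).
\]
In $\ell(\wh H_0,U_i)$, the first chain is bounded by $\wh H_0^{-1}(U_i)$. The second chain maps into $U_i$, which misses $V_j$. So $\ell(\wh H_0,U_i)\cdot V_j$ is the linking number of $\wh H_0^{-1}(U_i)$ and $\wh H_0^{-1}(V_j)$. It equals $n_b(i,j)$ for every $i\ne0$, because $U_0$ misses $U_i$ and $V_j$. Translating the second summand by $-i$, we obtain
\begin{equation}\label{eq:lk}
\ell(\wh H_0,\wh H_i)\cdot V_j=n_b(i,j)+n_b(-i,j-i).
\end{equation}

By additivity it suffices to treat the generators of $\pi_3M$. For spheres $a,a'$ in $\wh M$, the preimages of $U_i$ and $V_j$ under $[a,a']$ consist of untwisted parallel copies of the two components of a Hopf link. Their linking number is
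\[
(a\cdot U_i)(a'\cdot V_j)+(a'\cdot U_i)(a\cdot V_j).
\]
Under $a\circ\eta$ the preimages consist of Hopf fibers, and the linking number is $(a\cdot U_i)(a\cdot V_j)$. So $n_b$ vanishes on all generators other than the $[gS,hG]$, and so does $\dax$.

Let $b=[gS,hG]$, and put $x=\omega(g)$ and $y=\omega(h)$. Then $n_b(i,j)=1$ exactly for $(i,j)=(y,x)$. We evaluate the double sum in $\Theta(H)$ using \eqref{eq:lk}.
\begin{itemize}
\item If $y>0$, its only term has $(i,j)=(y,x)$ and equals $[0,x,x-y]$.
\item If $y<0$, its only term has $(i,j)=(-y,x-y)$ and equals $[0,x-y,x]$.
\item If $y=0$, the sum is zero, and so is $[0,x,x-y]$.
\end{itemize}
In each case the double sum is $[0,x,x-y]$. On the other hand, the words $g\bar h$ and $gt\bar h$ contribute the same terms to $\chi$, apart from the term of the inserted letter $t$. So \eqref{eq:dax-twin} gives $\chi(\dax b)=[0,x,x-y]$ as well, and $\Theta(H)=0$.
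\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interior}(1)]
By \eqref{eq:Hr}, the lifts of $H^r$ miss every $V_j$, so $\Theta(H^r)=\chi(r)$. Suppose that $K_r$ is isotopic to $K_{r'}$ in $M$. Then $H^r$, the isotopy, and the reverse of $H^{r'}$ form a self-homotopy of $U$. Lemma~\ref{lem:Theta} gives $\chi(r)=\chi(r')$.

For $n\geq2$ take
\[
r_n=\dax[w^nS,w^{n-1}G]=\langle w\rangle-\langle w^ntw^{1-n}\rangle.
\]
The disks $K_{r_n}$ are homotopic and have the common interior dual $G'$. Their relative Dax invariants vanish, since each $r_n$ lies in $\dax(\pi_3M)$. But $\chi(r_n)=[0,1,n]$, and these are distinct basis elements of $\mathcal T$. So no two of the disks are isotopic.
\end{proof}

\end{document}
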